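\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Parameterizations of uniformly rectifiable sets]{Lipschitz and bi-Lipschitz parameterizations of uniformly rectifiable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A75. Secondary: 30L05, 42B20}
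\keywords{Uniform rectifiability, regular mappings, chord-arc surfaces with small constant, prescribed Jacobian}

\begin{abstract}
We prove that a $d$-Ahlfors regular set of any co-dimension is uniformly rectifiable if and only if it is contained in the image of a single regular Lipschitz map defined on $\R^d$. This removes the $A_1$ weight from the parameterization theorem of David and Semmes, and shows that the big pieces in the definition of uniform rectifiability can be taken to be the whole set. The main construction works in metric spaces. We also show that for every $d\ge2$ there are smooth chord-arc surfaces in $\R^{d+1}$, with arbitrarily small constant, that have no bi-Lipschitz parameterization. This answers a question of Semmes in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Quantitative rectifiability began as a theory of curves, and in that setting its theorems end with a parameterization. A one-dimensional Ahlfors regular set in the plane whose $\beta$-numbers satisfy a Carleson condition \cite{Jo2}, or on which the Cauchy integral is bounded \cite{MMV}, lies on a single regular curve. The analytic half of this picture has been carried to higher dimensions. Uniform rectifiability is detected by the Riesz transform (see \cite{NToV} for co-dimension one, and the recent preprint \cite{Op} for the remaining cases), by the regularized distances of David, Engelstein and Mayboroda \cite{DEM}, and by Green functions \cite{FL}. The geometric half has lagged behind. For a set of dimension $d\ge2$, these theorems say that a fixed proportion of each ball lies on a Lipschitz image of $\R^d$. There is also a global parameterization, due to David and Semmes \cite{DS1}, but it is not Lipschitz: its gradient is only controlled by a weight.

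In this paper we show that the one-dimensional statement holds in all dimensions: a uniformly rectifiable set lies on a single regular Lipschitz surface. We also show that another feature of curves does not survive. A chord-arc curve has a bi-Lipschitz parameterization, and Semmes asked whether the same is true of chord-arc surfaces with small constant. It is not.

Let us fix some vocabulary. A complete metric space $(X,\rho)$ is $d$-Ahlfors regular if it carries a Borel measure $\mu$ such that
\begin{equation}\label{e:AR}
C_0^{-1}r^d\le\mu(B(x,r))\le C_0r^d\quad\text{for }x\in X\text{ and }r>0.
\end{equation}
Thus, as in \cite{DEM}, our sets are unbounded. We write $|A|$ for the Lebesgue measure of $A\subset\R^d$, and $B^d(0,r)$ for a ball in $\R^d$.

\begin{defi}\label{d:UR}
Let $0<d<n$ be integers. A closed $d$-Ahlfors regular set $E\subset\R^n$ is uniformly rectifiable if there are $\theta,L>0$ such that for $x\in E$ and $r>0$, some $L$-Lipschitz map $f:B^d(0,r)\to\R^n$ satisfies
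$$\mu\big(E\cap B(x,r)\cap f(B^d(0,r))\big)\ge\theta r^d.$$
\end{defi}

\begin{defi}\label{d:regular}
A map $f$ from a subset of $\R^d$ to a metric space is regular if it is Lipschitz and there is a constant $C$ such that the preimage of any ball, of any radius $r$, can be covered by $C$ balls of radius $r$.
\end{defi}

For a Lipschitz map defined on all of $\R^d$, this amounts to $|f^{-1}(B(y,r))|\le Cr^d$. Such maps were introduced by David \cite{Da1} as the analogue of the arclength parameterization of a regular curve.

\subsection{Regular surfaces and uniform rectifiability}
Our first result is the following.

\begin{thm}\label{t:main}
Let $0<d<n$ be integers, and let $E\subset\R^n$ be a closed $d$-Ahlfors regular set. The following are equivalent.
\begin{enumerate}
\item[(a)] $E$ is uniformly rectifiable.
\item[(b)] There is a constant $C$ such that for $x\in E$ and $r>0$, the whole set $E\cap B(x,r)$ is contained in the image of a $C$-Lipschitz map from $B^d(0,r)$ to $\R^n$.
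\item[(c)] There is a regular map $z:\R^d\to\R^{n+1}$ whose image contains $E\times\{0\}$.
\end{enumerate}
The constants in each condition depend only on $n$, $d$, $C_0$ and the constants in any other one.
\end{thm}

The closest earlier result is the theorem of David and Semmes \cite{DS1} that (a) holds if and only if $E\times\{0\}\subset z(\R^d)$ for a map $z:\R^d\to\R^{n+1}$ such that
$$|\nabla z|\le C\omega^{1/d}\quad\text{and}\quad\int_{z^{-1}(B(y,r))}\omega\le Cr^d,$$
where $\omega$ is some $A_1$ weight. Theorem \ref{t:main} says that we can take $\omega=1$. The natural way to remove the weight would be to change variables by a quasiconformal map with Jacobian comparable to $\omega$, but Bishop \cite{Bi} showed that there need not be one. As far as we know, even (b) was open for surfaces in $\R^3$. The higher-dimensional traveling salesman theorem of Azzam and Schul \cite{AS} controls measure rather than a parameterization. The constructions of Balka and Keleti \cite{BaK} and of Badger and Schul \cite{BS} do give Lipschitz maps, but they are designed for sets of dimension less than $d$.

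The proof does not use the ambient space until the very end. We say that a $d$-Ahlfors regular space $X$ has \emph{big pieces of bi-Lipschitz images} if there are $\theta,L>0$ such that every ball $B(x,r)$ contains a compact set $G$, with $\mu(G)\ge\theta r^d$, that admits an $L$-bi-Lipschitz embedding into $\R^d$. For subsets of $\R^n$ this is equivalent to Definition \ref{d:UR}, by \cite{Da2,Jo1}; see also \cite{DS1}. For the metric theory, see \cite{Sc,BHS}.

\begin{thm}\label{t:metric}
Let $d\ge1$ be an integer, and let $X$ be a $d$-Ahlfors regular metric space with big pieces of bi-Lipschitz images. Then there are a closed set $F\subset\R^d$ and a regular map from $F$ onto $X$, with constants that depend only on $d$, $C_0$, $\theta$ and $L$.
\end{thm}

Every analytic test for uniform rectifiability now produces a Lipschitz parameterization. For instance, Theorems 1.4 and 2.1 of \cite{DEM} say that \eqref{e:USFE} below holds if and only if $d$ is an integer and $E$ is uniformly rectifiable. Hence we get the following.

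\begin{cor}\label{c:USFE}
Let $0<d<n$ and $\alpha>0$, and let $\mu$ be a $d$-Ahlfors regular measure with support $E\subset\R^n$. Set $\delta(x)=\dist(x,E)$ and $D(x)=\big(\int|x-y|^{-d-\alpha}d\mu(y)\big)^{-1/\alpha}$. There is a constant $C$ such that
\begin{equation}\label{e:USFE}
\int_{B(x,r)\sm E}\big|\nabla(|\nabla D|^2)\big|^2\,\delta^{d+2-n}\le Cr^d\quad\text{for }x\in E\text{ and }r>0
\end{equation}
if and only if $d$ is an integer and $E\times\{0\}$ is contained in the image of a regular map from $\R^d$ to $\R^{n+1}$.
\end{cor}

Let us say where the difficulty lies. One can cover a big piece of $E$, then a big piece of each cube that was missed, and so on. Each generation has to be inserted in the domain of the previous one, where there is not enough room, and so the Lipschitz constant is multiplied at every step. We make room by compressing the part of the domain that has already been used. This takes a bi-Lipschitz map that increases volume everywhere on a prescribed set, with bounds that ignore the shape of the set. Such maps are built in Section \ref{s:inflate}. We then cut the remaining cubes into small ones and move these by translations, so that no distortion is passed on.

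We do not characterize arbitrary subsets of Lipschitz images of $\R^d$. Also, as in \cite{DS1}, the map in (c) uses one extra dimension.

\subsection{Small constants and bi-Lipschitz parameterizations}
Let $\Sigma\subset\R^{d+1}$ be a smooth, connected, properly embedded hypersurface, with surface measure $\sigma$ and unit normal $\nu$. Denote by $\nu_{x,r}$ the average of $\nu$ on $\Sigma\cap B(x,r)$. Following Semmes \cite{Se1}, the \emph{chord-arc constant} $\gamma(\Sigma)$ is the smallest $\gamma$ such that for $x\in\Sigma$ and $r>0$,
\begin{equation}\label{e:CASSC}
\begin{gathered}
\int_{\Sigma\cap B(x,r)}|\nu-\nu_{x,r}|\,d\sigma\le\gamma\,\sigma(\Sigma\cap B(x,r)),\\
|\langle y-x,\nu_{x,r}\rangle|\le\gamma r\quad\text{for }y\in\Sigma\cap B(x,r).
\end{gathered}
\end{equation}
When $\gamma(\Sigma)$ is small, $\Sigma$ is uniformly rectifiable, and its areas and geodesic distances are almost Euclidean at all scales. Semmes \cite{Se2} parameterized these surfaces by homeomorphisms that are locally in $W^{1,p}$ for large $p$, and asked whether the parameterization can be taken bi-Lipschitz. This is known under stronger assumptions, which bound the accumulated oscillation of $\Sigma$ at every point; see Toro \cite{To} and David and Toro \cite{DT}.

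\begin{thm}\label{t:CASSC}
Let $d\ge2$ and $\gamma>0$. For every $L\ge1$ there is a smooth hypersurface $\Sigma\subset\R^{d+1}$, diffeomorphic to $\R^d$ and equal to a hyperplane outside a compact set, such that $\gamma(\Sigma)\le\gamma$ and there is no $L$-bi-Lipschitz map from $\Sigma$ onto $\R^d$. There is also a smooth hypersurface, diffeomorphic to $\R^d$ and with chord-arc constant at most $\gamma$, that is not bi-Lipschitz equivalent to $\R^d$.
\end{thm}

Ahlfors regular surfaces with good topology and no bi-Lipschitz parameterization were found by Semmes \cite{Se3} and Bishop \cite{Bi}. The obstruction that we use is Bishop's: one can remove almost all the area of a cube by punching holes so sparse that curves go around them at almost no cost in length. What we add is a way to realize this obstruction, in every dimension $d\ge2$, with an arbitrarily small chord-arc constant.

\section{Bi-Lipschitz maps that inflate a given set}\label{s:inflate}

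In this section we solve a Jacobian inequality in the cube $I=[0,1]^d$.

\begin{thm}\label{t:inflate}
For $0<\eta<1$ and $\Lambda_0\ge1$, there is a constant $M=M(d,\eta,\Lambda_0)$ with the following property. If $1\le\Lambda\le\Lambda_0$ and $H\subset I$ is a measurable set with $\Lambda|H|\le1-\eta$, then there is an $M$-bi-Lipschitz homeomorphism $h$ of $\R^d$ such that $h(I)\subset I$ and
$$|h(A)|\ge\Lambda|A|\quad\text{for every measurable }A\subset H.$$
\end{thm}

The corresponding equation, with a bounded density on the whole cube, may have no bi-Lipschitz solution \cite{BuK,Mc}. In the plane the inequality was solved by Fischer and Kneuss \cite{FK}, with the help of a covering theorem of Alberti, Cs\"ornyei and Preiss. We will instead follow vector fields that are obtained by dualizing a weak type estimate. This device is classical; it goes back to Uy \cite{Uy} and to Davie and {\O}ksendal \cite{DO}. Weak type estimates play a related role in \cite{DR}.

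\begin{lem}\label{l:div}
If $H\subset I$ is measurable and $|H|\le1-\eta$, there is a vector field $v:\R^d\to\R^d$ such that $\Lip(v)\le C_d/\eta$, $\dv v=1$ almost everywhere on $H$, and $v_i(x)=0$ whenever $x_i\in\Z$.
\end{lem}

\begin{proof}
We work on the torus $\T=\R^d/(2\Z)^d$, with its probability measure. Let $\widetilde H\subset\T$ be the union of the images of $H$ under the $2^d$ diagonal matrices $\sigma$ with entries $\pm1$. Its complement has measure at least $\eta$.

Let $T_{ij}$ be the Fourier multiplier with symbol $\xi_i\xi_j/|\xi|^2$ for $\xi\ne0$, and $0$ for $\xi=0$. For a matrix field $W\in L^2(\T)$, set $TW=\sum_{i,j}T_{ij}W_{ij}$. The Calder\'on--Zygmund theorem says that
\begin{equation}\label{e:weak}
\text{the measure of }\{|TW|\ge\lambda\}\text{ is at most }C_d\lambda^{-1}\|W\|_{L^1}.
\end{equation}

The gradients $\nabla v$ of maps $v\in W^{1,2}(\T;\R^d)$ form a closed subspace of $L^2$. Call $Y$ its orthogonal complement. The rows of any $V\in Y$ are divergence free, so $TV=0$. Consider the fields
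$$W=V+g\,\mathrm{Id},\quad\text{where }V\in Y,\ g\in L^2(\T),\text{ and }g=0\text{ outside }\widetilde H.$$
For such a field $TW=g-\int g$. Thus $|TW|=|\int g|$ outside $\widetilde H$, and \eqref{e:weak} yields
$$\Big|\int g\Big|\le C_d\,\eta^{-1}\|W\|_{L^1}.$$
So $W\mapsto\int g$ is a well defined linear form, which is bounded for the $L^1$ norm. By the Hahn--Banach theorem, it is given by a matrix field $A$ with $\|A\|_\infty\le C_d/\eta$. Taking $g=0$, we see that $A$ is orthogonal to $Y$. Hence $A=\nabla v$ for a periodic Lipschitz map $v$. Taking $V=0$, we see that $\dv v=1$ almost everywhere on $\widetilde H$.

Finally, replace $v(x)$ with $2^{-d}\sum_\sigma\sigma v(\sigma x)$. This preserves the Lipschitz bound and the divergence on $\widetilde H$. Now $v_i$ is odd and $2$-periodic in $x_i$, so it vanishes when $x_i\in\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inflate}]
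Suppose that $H'\subset I$ and $|H'|\le1-\eta/2$, and let $v$ be the field that Lemma \ref{l:div} gives for $H'$. If $\tau>0$ is small enough, depending on $d$ and $\eta$, then $\tau\Lip(v)\le1/2$, and $\mathrm{id}+\tau v$ is a $2$-bi-Lipschitz homeomorphism of $\R^d$. It maps $I$ into $I$, because $\tau|v_i(x)|\le\dist(x_i,\Z)$. Almost everywhere on $H'$ its Jacobian is $1+\tau+O(\tau^2)$, and so lies between $e^{\tau-C_2\tau^2}$ and $e^{\tau+C_2\tau^2}$, where $C_2=C_2(d,\eta)$.

Set $t=\log\Lambda+\eta/4$ and $\tau=t/N$. We choose $N=N(d,\eta,\Lambda_0)$ so large that the above applies and $C_2\tau t\le\eta/4$. Let $h_0=\mathrm{id}$ and $h_{j+1}=(\mathrm{id}+\tau v^j)\circ h_j$, where $v^j$ is the field associated to $H'=h_j(H)$. As long as the construction is defined, the area formula gives
$$e^{j(\tau-C_2\tau^2)}|A|\le|h_j(A)|\le e^{j(\tau+C_2\tau^2)}|A|\quad\text{for }A\subset H.$$
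For $j\le N$ it follows that $|h_j(H)|\le\Lambda e^{\eta/2}|H|\le(1-\eta)e^{\eta/2}\le1-\eta/2$. So we can perform $N$ steps. The map $h=h_N$ is $2^N$-bi-Lipschitz, and $|h(A)|\ge e^{t-\eta/4}|A|=\Lambda|A|$.
\end{proof}

\section{Big pieces imply a single Lipschitz image}\label{s:layout}

We now prove Theorem \ref{t:metric}. Throughout this section $X$ is as in that theorem, and all constants depend only on $d$, $C_0$, $\theta$ and $L$.

We use the nested cubes of \cite[Theorem 2.1]{KRS}. There are Borel partitions $\cD_k$ of $X$, $k\in\Z$, each refining the previous one, with the following properties. If we set $\ell(Q)=4^{-k}$ for $Q\in\cD_k$, then $\diam Q\le\ell(Q)$, and $Q$ contains a ball $B(x_Q,c\ell(Q))$. In addition, there is a point $x_0$ such that for every $k$, some cube of $\cD_k$ contains $B(x_0,c4^{-k})$. We regard cubes of different generations as different. By \eqref{e:AR}, $\mu(Q)\simeq\ell(Q)^d$.

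It is easier to construct the inverse of the parameterization. This inverse is allowed to tear $X$ along the boundaries of cubes.

\begin{thm}\label{t:layout}
There is a map $\Phi:X\to\R^d$ such that
\begin{equation}\label{e:layout}
C^{-1}\rho(x,y)\le|\Phi(x)-\Phi(y)|\le C\ell(P)
\end{equation}
for all $x,y\in X$ and every cube $P$ that contains both points.
\end{thm}

Let us first see how Theorem \ref{t:metric} follows. Any two points lie in a common cube, so $\Phi^{-1}$ is Lipschitz. It extends to a Lipschitz map $f$ from $F=\overline{\Phi(X)}$ onto $X$. The set $f^{-1}(B(x,r))$ is contained in the closure of $\Phi(B(x,2r))$. Since $B(x,2r)$ meets a bounded number of cubes $P$ with $r\le\ell(P)<4r$, the upper bound in \eqref{e:layout} shows that $f$ is regular.

We will obtain $\Phi$ from a nested packing of boxes, an idea that is used in \cite{BS} for sets of lower dimension. To each cube $Q$ we associate the box
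$$\Pi(Q)=\big[0,\mu(Q)\ell(Q)^{1-d}\big]\times[0,\ell(Q)]^{d-1}.$$
Its sides are comparable to $\ell(Q)$, and its volume is exactly $\mu(Q)$. Given a box $\Pi$, we write $\Pi^\circ$ for the concentric closed box that is $1-\eta$ times as large. The constant $\eta$ is provided by the next lemma, which performs one step of the packing.

\begin{lem}\label{l:step}
There are constants $\eta\in(0,1/2)$ and $C\ge1$ such that for every cube $Q$ we can find
\begin{itemize}
\item a compact set $K\subset Q$ and a map $\varphi:K\to\Pi(Q)^\circ$,
\item a partition $\cR(Q)$ of $Q\sm K$ into strict descendants of $Q$,
\item for each $R\in\cR(Q)$, a translate $\Pi_R\subset\Pi(Q)^\circ$ of $\Pi(R)$,
\end{itemize}
with the following property. Set $\ell(x)=0$ and $Y(x)=\{\varphi(x)\}$ for $x\in K$, and set $\ell(x)=\ell(R)$ and $Y(x)=\Pi_R^\circ$ for $x\in R\in\cR(Q)$. If $x,y\in Q$ do not lie in the same cube of $\cR(Q)$, then
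\begin{equation}\label{e:step}
C^{-1}\rho(x,y)\le|p-q|\le C\big(\rho(x,y)+\ell(x)+\ell(y)\big)
\end{equation}
for all $p\in Y(x)$ and $q\in Y(y)$.
\end{lem}

\begin{proof}
By hypothesis there are a compact set $G\subset Q$, with $\mu(G)\ge2\theta_1\mu(Q)$, and an $L$-bi-Lipschitz map $\psi:G\to\R^d$. Here $\theta_1\in(0,1/2]$ does not depend on $Q$. We fix $\eta\in(0,1/2)$ so small that
\begin{equation}\label{e:eta}
(1-\eta)^{d+1}\ge(1+\eta)(1-\theta_1).
\end{equation}

For a nonempty compact set $K\subset Q$, let $\cW(K)$ be the family of maximal descendants $S$ of $Q$ such that $\dist(S,K)\ge\ell(S)$. These cubes form a partition of $Q\sm K$, and by maximality
\begin{equation}\label{e:whitney}
\ell(S)\le\dist(x,K)\le8\ell(S)\quad\text{for }x\in S\in\cW(K).
\end{equation}

\medskip\noindent{\bf Step 1: opening holes in the big piece.}
For $S\in\cW(G)$, let $y_S$ be a point of $G$ closest to $x_S$. Remove open balls around these points, and set
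$$K=G\sm\bigcup_{S\in\cW(G)}B(y_S,\eps\ell(S)).$$
Then $\mu(G\sm K)\le C\eps^d\mu(Q)$. We fix $\eps$ so small that $\mu(K)\ge\theta_1\mu(Q)$. We claim that for every $S\in\cW(K)$ there is a point $w_S\in G$ such that
\begin{equation}\label{e:anchor}
\rho(w_S,x_S)\le C\ell(S)\quad\text{and}\quad\dist(w_S,K)\ge C^{-1}\ell(S).
\end{equation}
Indeed, let $t=\dist(x_S,K)$, which lies between $\ell(S)$ and $8\ell(S)$. If $\dist(x_S,G)\le t/2$, take for $w_S$ a point of $G$ closest to $x_S$. Otherwise, $x_S$ lies in a cube $S'\in\cW(G)$ with $t/16\le\ell(S')\le t$, and we take $w_S=y_{S'}$. Then $\rho(w_S,x_S)\le9t$ and $\dist(w_S,K)\ge\eps t/16$.

\medskip\noindent{\bf Step 2: a small room for each Whitney cube.}
From now on $S$ ranges over $\cW(K)$. Let $B_S$ be the ball with center $\psi(w_S)$ and radius $\frac12\dist(\psi(w_S),\psi(K))$. By \eqref{e:whitney} and \eqref{e:anchor}, this radius is comparable to $\ell(S)$. If $B_S$ meets $B_{S'}$, the two radii are comparable, so $\ell(S')\simeq\ell(S)$ and $\rho(x_S,x_{S'})\le C\ell(S)$. Hence each $B_S$ meets at most $C$ other balls.

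Enumerate $\cW(K)$. We choose, one after the other, closed Euclidean cubes $I_S$ centered in $\frac12B_S$, such that
$$|I_S|=\kappa\mu(S),\qquad2I_S\subset B_S,\qquad\text{the cubes }2I_S\text{ are pairwise disjoint.}$$
This is possible if the constant $\kappa\in(0,1)$ is small enough. Indeed, when we come to $S$, at most $C$ earlier cubes $2I_{S'}$ meet $B_S$. Each has volume at most $C\kappa\ell(S)^d$, so together they rule out a set of centers of measure at most $C\kappa\ell(S)^d$.

For $x\in K$, set $\ell_0(x)=0$, $w(x)=x$ and $Y_0(x)=\{\psi(x)\}$. For $x\in S$, set $\ell_0(x)=\ell(S)$, $w(x)=w_S$ and $Y_0(x)=I_S$. We claim that if $x$ and $y$ do not lie in the same cube of $\cW(K)$, then
\begin{equation}\label{e:first}
|p-q|\simeq\rho(x,y)+\ell_0(x)+\ell_0(y)\quad\text{for }p\in Y_0(x),\ q\in Y_0(y).
\end{equation}
We have $\rho(x,w(x))+|p-\psi(w(x))|\le C\ell_0(x)$, and similarly for $y$. Since $\psi$ is bi-Lipschitz, this gives the upper bound in \eqref{e:first}, and also
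$$\rho(x,y)\le C\big(|p-q|+\ell_0(x)+\ell_0(y)\big).$$
If $x\in S$, then $q\notin2I_S$, so $\ell_0(x)\le C|p-q|$. The same holds for $\ell_0(y)$, and \eqref{e:first} follows.

\medskip\noindent{\bf Step 3: inflating the rooms.}
All the sets $Y_0(x)$ lie in a Euclidean cube $J$ with $2\mu(Q)\le|J|\le C\mu(Q)$. Let $A_1$ be a similarity that maps $J$ onto $I$, and let $A_2$ be the diagonal affine map that sends $I$ onto $\Pi(Q)^\circ$. Set
$$H=A_1\Big(\bigcup_SI_S\Big)\quad\text{and}\quad\Lambda=\frac{(1-\eta)|J|}{\kappa(1-\theta_1)\mu(Q)}.$$
Then $1\le\Lambda\le C$. Since $|H|=\kappa\mu(Q\sm K)/|J|$ and $\mu(Q\sm K)\le(1-\theta_1)\mu(Q)$, we also have $\Lambda|H|\le1-\eta$. Let $h$ be given by Theorem \ref{t:inflate}, and set $g=A_2\circ h\circ A_1$. This is a $C$-bi-Lipschitz homeomorphism of $\R^d$, and $g(J)\subset\Pi(Q)^\circ$. By \eqref{e:eta},
\begin{equation}\label{e:room}
|g(I_S)|\ge(1-\eta)^d\mu(Q)\,\frac{\Lambda\kappa\mu(S)}{|J|}=\frac{(1-\eta)^{d+1}}{1-\theta_1}\,\mu(S)\ge(1+\eta)\mu(S).
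\end{equation}
We set $\varphi=g\circ\psi$ on $K$.

\medskip\noindent{\bf Step 4: packing.}
The room $g(I_S)$ now has enough volume for $S$, but it has the wrong shape. So we cut $S$. Let $m$ be a large constant, and let $\cR(Q)$ consist of the descendants, $m$ generations down, of all the cubes $S\in\cW(K)$.

Fix $S$, set $s=2^{-m}\ell(S)$ and $\ell=4^{-m}\ell(S)$, and tile $\R^d$ by translates of the brick $[0,s]\times[0,\ell]^{d-1}$. A point of $g(I_S)$ that does not belong to a brick contained in $g(I_S)$ is the image of a point within $Cs$ of $\partial I_S$. These points have total measure at most $C2^{-m}\mu(S)$. By \eqref{e:room}, the bricks contained in $g(I_S)$ have total volume at least $(1+\eta-C2^{-m})\mu(S)$.

The boxes $\Pi(R)$, for $R\in\cR(Q)$ and $R\subset S$, have the same cross-section as the bricks. Their lengths are at most $C2^{-m}s$, and their total volume is $\mu(S)$. We place them end to end in these bricks, and start a new brick whenever the next box does not fit. Each brick that we leave is filled up to a proportion at least $1-C2^{-m}$. If we choose $m$ so that
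$$(1-C2^{-m})(1+\eta-C2^{-m})>1,$$
we never run out of bricks. This gives translates $\Pi_R\subset g(I_S)$ with disjoint interiors.

It remains to check \eqref{e:step}. If $x$ and $y$ do not lie in the same cube $S$, it follows from \eqref{e:first}, because $Y(x)\subset g(Y_0(x))$, $\ell_0(x)=4^m\ell(x)$, and $g$ is bi-Lipschitz. Suppose now that $x\in R$ and $y\in R'$, where $R\ne R'$ are contained in the same $S$. Then $p\in\Pi_R^\circ$, while $q$ is not in the interior of $\Pi_R$. Therefore
$$C^{-1}\ell(R)\le|p-q|\le\diam g(I_S)\le C\ell(R).$$
Since $\rho(x,y)\le\ell(S)=4^m\ell(R)$, we get \eqref{e:step} in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:layout}]
We first define $\Phi$ on a fixed cube $Q^*$. Apply Lemma \ref{l:step} to $Q^*$. Then apply it to each $R\in\cR(Q^*)$, translate the outcome from $\Pi(R)$ to $\Pi_R$, and continue indefinitely. The cubes to which the lemma is applied will be called top cubes. If $x$ belongs to the set $K$ of some top cube, let $\Phi(x)$ be the translated point $\varphi(x)$. Otherwise $x$ lies in an infinite decreasing sequence of top cubes. Their boxes are nested and shrink to a point, which we call $\Phi(x)$. By construction, $\Phi$ maps every top cube $R$ into its box $\Pi_R^\circ$.

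Let $x\ne y$ be points of $Q^*$, and let $Q$ be the last top cube that contains both. Since we have only used translations, \eqref{e:step} for $Q$ applies to $\Phi(x)$ and $\Phi(y)$. This gives the lower bound in \eqref{e:layout}. Let $P$ be any cube that contains $x$ and $y$. If $x\in R\in\cR(Q)$, then $y\notin R$, so $R$ is a descendant of $P$. Thus $\ell(x)\le\ell(P)$, and likewise $\ell(y)\le\ell(P)$. This gives the upper bound.

Now let $Q_j$, $j\ge0$, be the cube with $\ell(Q_j)=4^j$ that contains $x_0$. These cubes exhaust $X$. Set $Q_{-1}=\emptyset$. On $Q_j\sm Q_{j-1}$ we use the map just constructed for $Q^*=Q_j$, followed by the translation by $A4^je_1$, where $A$ is a large constant. We only need to check \eqref{e:layout} when $x\in Q_{j-1}$ and $y\in Q_j\sm Q_{j-1}$. In this case $|\Phi(x)-\Phi(y)|\simeq4^j$ and $\rho(x,y)\le4^j$, and every cube $P$ that contains both points has $\ell(P)\ge4^j$.
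\end{proof}

\section{$E$ lies on a regular surface}\label{s:extension}

To deduce Theorem \ref{t:main}, we need to extend the map of Theorem \ref{t:metric} without losing its regularity. We do this by folding the complement of $F$ at the scale of the distance to $F$.

\begin{thm}\label{t:extension}
Let $d\le n$, let $F\subset\R^d$ be closed and nonempty, and let $f:F\to\R^n$ be regular. Then there is a regular map $z:\R^d\to\R^{n+1}$ such that $z=(f,0)$ on $F$. Its constants depend only on $d$ and those of $f$.
\end{thm}

\begin{proof}
By Kirszbraun's theorem, we may extend $f$ to an $L_1$-Lipschitz map on $\R^d$, with $L_1\ge1$. Set $\delta(x)=\dist(x,F)$. For $1\le i\le d$, define
\begin{equation}\label{e:fold}
u_i(x)=\inf\big\{|x_i-a|+|\delta(x)-b|\ ;\ b\in2^{\Z},\ a\in b\Z\big\}.
\end{equation}
This function is $2$-Lipschitz and vanishes on $F$. For $x\notin F$, the choice of $b$ with $b\le\delta(x)<2b$ shows that $u_i(x)\le\delta(x)-b/2\le\frac34\delta(x)$. Thus the infimum is attained at a pair $(a,b)$ such that
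\begin{equation}\label{e:pair}
\delta(x)/4\le b\le2\delta(x)\quad\text{and}\quad|x_i-a|\le\delta(x).
\end{equation}
We view $u=(u_1,\dots,u_d)$ as a map to $\R^d\subset\R^n$, and set
$$z(x)=\big(f(x)+2L_1u(x),\,\delta(x)\big).$$
This map is Lipschitz and equals $(f,0)$ on $F$.

Let $B\subset\R^n\times\R$ be the ball with center $(y,t)$ and radius $r$. If $z(x)\in B$ and $x^*$ is a point of $F$ closest to $x$, then $|x-x^*|\le|t|+r$ and $|f(x^*)-y|\le C(|t|+r)$. Since $f$ is regular on $F$, it follows that $z^{-1}(B)$ can be covered by $C$ balls of radius $|t|+r$. This is enough when $|t|\le2r$. When $t<-2r$, the preimage is empty.

Suppose that $t>2r$. Then $t/2\le\delta\le2t$ on $z^{-1}(B)$, and this set is covered by $C$ balls of radius $t$. By \eqref{e:pair}, only a bounded number of minimizing pairs $(a,b)$ occur. So we can split $z^{-1}(B)$ into at most $C$ sets, on each of which
$$u_i(x)=\pm x_i\pm\delta(x)+\text{constant}\qquad(1\le i\le d),$$
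with fixed signs. If $x$ and $x'$ lie in one of these sets, then
$$|x-x'|\le|u(x)-u(x')|+\sqrt d\,|\delta(x)-\delta(x')|\le\frac{2r+L_1|x-x'|}{2L_1}+2\sqrt d\,r.$$
Hence $|x-x'|\le Cr$, and $z$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If (a) holds, then $E$ has big pieces of bi-Lipschitz images, and Theorems \ref{t:metric} and \ref{t:extension} give (c).

Assume (c). The preimage under $z$ of $(E\cap B(x,r))\times\{0\}$ is the union of at most $C$ sets of diameter at most $2r$. Translate these sets so that they lie in $B^d(0,Cr)$, at mutual distances at least $r$. Then $z$ induces a map from their union onto $E\cap B(x,r)$. This map is $C$-Lipschitz, because its image has diameter at most $2r$. We extend it, rescale the domain, and get (b).

Finally, (b) implies (a) by \eqref{e:AR}.
\end{proof}

\section{Small chord-arc constants do not give bi-Lipschitz maps}\label{s:CASSC}

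In this section $d\ge2$, and constants denoted by $C$ depend only on $d$. We will deduce Theorem \ref{t:CASSC} from the following local statement.

\begin{thm}\label{t:local}
Let $\eps>0$ be small enough, depending on $d$. Let $L\ge1$ be an integer, and set $R=30L^2$. There is a smooth embedding $F:\R^d\to\R^{d+1}$, with $F(x)=(x,0)$ outside $(-R,R)^d$ and $|F(x)-(x,0)|\le\eps$ everywhere, such that $\Sigma=F(\R^d)$ has the following properties.
\begin{enumerate}
\item[(i)] $\gamma(\Sigma)\le C\eps$ and $\int_\Sigma|\nu-e_{d+1}|\,d\sigma\le C\eps R^d$.
\item[(ii)] If a set $\Sigma'$ coincides with $\Sigma$ in $B(0,2\sqrt dR)$, there is no $L$-bi-Lipschitz map from $\Sigma'$ onto $\R^d$.
\end{enumerate}
\end{thm}

Here is the plan. We alternate two operations, at rapidly decreasing scales. The first punches holes in the active part of the surface until half of its area is gone. The second corrugates what is left, with slope $\eps$. Since the active area decays geometrically, the normal has small mean oscillation. A curve that avoids all the holes goes through all the corrugations, so it is very long. But in $\R^d$ there is always a short curve that avoids the holes.

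We start with this last fact, which is a version of the key observation of \cite{Bi}. Holes of relative size $a$ remove a proportion $a^d$ of the volume, but only cost a proportion $a^{d+1}$ of the length.

\begin{lem}\label{l:avoid}
There are constants $a_0\in(0,1/100)$ and $C_1$, depending only on $d$, with the following property. Let $0<a\le a_0$ and $p,q\in\R^d$, and let $t_1,\dots,t_J>0$ satisfy $t_1\le a^{d+1}|p-q|$ and $t_{i+1}\le a^{d+2}t_i$. For each $i$, let $Z_i\subset\R^d$ be a $t_i$-separated set. Then there is a path $\Gamma$, with endpoints within $2t_1$ of $p$ and $q$, such that
$$\mathrm{length}(\Gamma)\le(1+C_1a^{d+1})^J|p-q|\quad\text{and}\quad\dist(\Gamma,Z_i)\ge at_i/2\ \text{ for all }i.$$
\end{lem}

\begin{proof}
We first treat one scale. Let $Z$ be $t$-separated, and let $\Gamma$ be a polygonal path with $k$ sides and length $\ell$. We claim that by moving the points of $\Gamma$ by at most $t$, we can get a polygonal path $\Gamma'$, with $k'$ sides and length $\ell'$, such that
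\begin{equation}\label{e:onescale}
\dist(\Gamma',Z)\ge at,\qquad\ell'\le(1+Ca^{d+1})\ell+Ckt,\qquad k'\le C(k+\ell/t).
\end{equation}

We may assume that $t=1$. Move each vertex by at most $2/5$, to a point at distance at least $2/5$ from $Z$. This adds at most $k$ to the length. Next, translate the path by a vector $v$ with $|v|\le1/20$. Call a pair formed by a side and a point $\zeta\in Z$ bad if, after the translation, they are at distance less than $a$. A side of length $\lambda$ can form a bad pair with at most $C(\lambda+1)$ points, and each of these pairs is bad for a proportion at most $Ca^{d-1}$ of the vectors $v$. So we can choose $v$ with at most $Ca^{d-1}(\ell+k)$ bad pairs.

The closed balls $\overline B(\zeta,1/3)$, $\zeta\in Z$, are disjoint and contain no vertex. For each bad pair, the side therefore crosses this ball along a full chord, whose midpoint is within $a$ of $\zeta$. Push the midpoint away from $\zeta$, perpendicularly to the chord, until it is at distance $2a$ from $\zeta$. Replace the chord with the two segments that join this point to its ends. These segments stay in the ball, they remain at distance at least $a$ from $\zeta$, and they are longer than the chord by at most $Ca^2$. This proves \eqref{e:onescale}.

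Now start from the segment $[p,q]$, and apply the claim to $Z_1,\dots,Z_J$ in turn. Let $k_i$ and $\ell_i$ be the number of sides and the length after $i$ steps. Set $\lambda_i=(1+2Ca^{d+1})^i|p-q|$, with $C$ as in \eqref{e:onescale}. We check by induction that
$$\ell_i\le\lambda_i\quad\text{and, if }i<J,\quad k_it_{i+1}\le a^{d+1}\lambda_i.$$
This holds for $i=0$. If it holds for $i$, then \eqref{e:onescale} gives $\ell_{i+1}\le\lambda_{i+1}$ and $k_{i+1}t_{i+2}\le2Ca^{d+2}\lambda_i$, which is enough when $2Ca_0\le1$. Finally, the steps after the $i$-th move the path by at most $2t_{i+1}\le at_i/2$, and all the steps together move it by at most $2t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
We assume that $\eps\le1/100$ and $(1+\eps)^d\le3/2$.

\medskip\noindent{\bf The parameters.}
The profile of the corrugations is the function
$$\phi(y)=\sum_{i=1}^{d+1}3^{-i}\cos y_i,\qquad y\in\R^{d+1}.$$
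It satisfies $|\phi|\le1/2$ and $|\nabla\phi|\le1/2$. It is not constant on any line, because the first term that varies along the line oscillates more than all the following ones together. By analyticity, periodicity and compactness, there is a constant $c_*\in(0,1]$ such that every segment $[p,q]$ of length $1$ contains a point $m$ with
\begin{equation}\label{e:profile}
|\phi(m)-\phi(p)|\ge c_*.
\end{equation}
Define $\kappa>0$ by $1+3\kappa=(1+\eps^2c_*^2/4)^{1/2}$. Choose $N$ so that $(1+\kappa)^N\ge4L^2$, and set $M=2^NL$. Then take an odd integer $b$ so large that $a=4\sqrt d\,M^2/b$ satisfies
\begin{equation}\label{e:b}
a\le a_0\quad\text{and}\quad(1+C_1a^{d+1})^{Nb^d}\le2.
\end{equation}
This is possible because $a^{d+1}b^d$ tends to $0$ as $b$ tends to infinity.

For an integer $k\ge0$, divide $[-R,R]^d$ into grid cubes of side $b^{-k}$. The \emph{holes of level $k$} are the closed cubes of side $b^{-k-1}$ that are concentric with these grid cubes. Whether a point lies in a hole of level $k$ depends on the digits of rank $k+1$ of its coordinates in base $b$. So different levels are independent. In a grid cube of side $b^{-k_0}$, the points that avoid the holes of $b^d$ given levels $k\ge k_0$ form a proportion
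\begin{equation}\label{e:half}
(1-b^{-d})^{b^d}\le1/2.
\end{equation}

\medskip\noindent{\bf The construction.}
We choose, in this order, $\cK_1,s_1,\cK_2,s_2,\dots,\cK_N,s_N$. Each $\cK_j$ is a set of $b^d$ levels, all larger than the previous ones, and each $s_j$ is a small positive number. Let $\Omega_j$ be the cube $(-R,R)^d$ minus the holes with levels in $\cK_1\cup\dots\cup\cK_j$. Choose $\chi_j\in C_c^\infty(\Omega_j)$, with $0\le\chi_j\le1$, which equals $1$ at the points of $[-R+1,R-1]^d$ that lie outside the doubles of these holes. Set $F_0(x)=(x,0)$ and
\begin{equation}\label{e:Fj}
F_j=F_{j-1}+\eps s_j\,\chi_j\,\phi(F_{j-1}/s_j)\,\nu_{j-1}.
\end{equation}
Here $\nu_j(x)$ is the oriented unit normal to $F_j(\R^d)$ at $F_j(x)$. We write $\sigma_j$ for the pullback to $\R^d$ of the surface measure, and
$$\Delta_j(x,r)=\{y\in\R^d\ ;\ |F_j(y)-F_j(x)|<r\}.$$

We take the levels so large and so sparse that the following two conditions hold.
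\begin{enumerate}
\item[(K1)] If $k_1<k_2<\dots$ are the levels used, the numbers $t_i=b^{-k_i}/M$ satisfy $t_1\le a^{d+1}/L$ and $t_{i+1}\le a^{d+2}t_i$.
\item[(K2)] If $j\ge2$ and $P$ is a grid cube of side $b^{-\min\cK_j}$, then $\diam F_{j-2}(P)\le s_{j-1}$, and the density of $\sigma_{j-2}$ varies by at most a factor $2$ on $P$.
\end{enumerate}
Once $\cK_j$ and $\chi_j$ are chosen, we take $s_j$ so small that the following four conditions hold.
\begin{enumerate}
\item[(S1)] $s_j\le1/10$, and $s_j\le\kappa s_{j-1}/2$ if $j\ge2$.
\item[(S2)] For all $x,y\in\R^d$,
$$|(F_j-F_{j-1})(x)-(F_j-F_{j-1})(y)|\le\eps|F_{j-1}(x)-F_{j-1}(y)|.$$
\item[(S3)] For $x\in\R^d$ and $r\le100s_j$, the number $\sigma_{j-1}(\Delta_{j-1}(x,r))$ is within a factor $2$ of $|B^d(0,r)|$. On $\Delta_{j-1}(x,r)$ we have
$$|\nu_{j-1}-\nu_{j-1}(x)|\le\eps\quad\text{and}\quad|\langle F_{j-1}-F_{j-1}(x),\nu_{j-1}(x)\rangle|\le\eps r.$$
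\item[(S4)] If $|F_{j-1}(x)-F_{j-1}(y)|=s_j$, every path from $x$ to $y$ in $\{\chi_j=1\}$ contains a point $w$ such that
$$|F_j(x)-F_j(w)|+|F_j(w)-F_j(y)|\ge(1+2\kappa)s_j.$$
\end{enumerate}

Let us check that this can be done. By induction, $F_{j-1}$ is a smooth bi-Lipschitz embedding that equals $F_0$ outside a compact set. So (S3) holds for small $s_j$. Also, $\chi_j\nu_{j-1}$ is a Lipschitz function of $F_{j-1}$. Since $|\nabla\phi|\le1/2$, we get the inequality in (S2) with the constant $\eps/2+O(s_j)$. Then (S2) shows that $F_j$ is again a smooth bi-Lipschitz embedding.

For (S4), set $p=F_{j-1}(x)/s_j$, $q=F_{j-1}(y)/s_j$ and $e=\nu_{j-1}(x)$, and let $m\in[p,q]$ satisfy \eqref{e:profile}. By continuity, the path contains a point $w$ such that the orthogonal projection of $p'=F_{j-1}(w)/s_j$ on the line through $p$ and $q$ is $m$. Set $\beta=|p'-m|$. If $\beta\ge10$, the desired inequality follows from (S2). So assume that $\beta\le10$. Up to errors that tend to $0$ uniformly with $s_j$, the vectors $q-p$ and $p'-p$ are orthogonal to $e$, and the images of $x,w,y$ under $F_j/s_j$ are
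$$p+\eps\phi(p)e,\qquad p'+\eps\phi(p')e,\qquad q+\eps\phi(q)e.$$
Up to the same errors, the broken line through these points advances by $1$ in the direction $q-p$, and its first side has a component orthogonal to $q-p$ of length
$$\big(\beta^2+\eps^2|\phi(p')-\phi(p)|^2\big)^{1/2}\ge\max\{\beta,\eps(c_*-\beta)\}\ge\eps c_*/2.$$
Its length is therefore at least $(1+\eps^2c_*^2/4)^{1/2}-o(1)=1+3\kappa-o(1)$. This gives (S4).

We set $F=F_N$. By (S1), $|F-F_0|\le\eps$, and by (S2), $F$ is $2^N$-bi-Lipschitz. It is convenient to put $s_0=+\infty$, $s_{N+1}=0$, and $\Omega_j=\emptyset$ for $j>N$.

\medskip\noindent{\bf The chord-arc constant is small.}
Outside $\Omega_i$, we have $\nu_i=\nu_{i-1}$ and $\sigma_i=\sigma_{i-1}$. In $\Omega_i$, (S2) gives
\begin{equation}\label{e:onecorr}
|\nu_i-\nu_{i-1}|\le C\eps\quad\text{and}\quad(1-\eps)^d\le\frac{d\sigma_i}{d\sigma_{i-1}}\le\frac32.
\end{equation}

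Fix $x\in\R^d$ and $r>0$, and set $\Delta=\Delta_N(x,r)$. Let $j\in\{0,\dots,N\}$ be such that $s_{j+1}<r\le s_j$. Set $e=\nu_{j-1}(x)$ if $j\ge1$, and $e=e_{d+1}$ if $j=0$. By (S2) and (S3), or trivially if $j=0$,
\begin{equation}\label{e:levelj}
\sigma_j(\Delta_j(x,r/2))\simeq\sigma_j(\Delta_j(x,3r))\simeq r^d,
\end{equation}
and on $\Delta_j(x,3r)$ we have $|\nu_j-e|\le C\eps$ and $|\langle F_j-F_j(x),e\rangle|\le C\eps r$. Moreover, $|F-F_j|\le2\eps s_{j+1}\le2\eps r$. Hence $\Delta_j(x,r/2)\subset\Delta\subset\Delta_j(x,2r)$, and
\begin{equation}\label{e:flat}
|\langle F-F(x),e\rangle|\le C\eps r\quad\text{on }\Delta.
\end{equation}

Next we claim that
\begin{equation}\label{e:decay}
\sigma_j(\Delta\cap\Omega_{j+k})\le C2^{-k}r^d\quad\text{for }k\ge1.
\end{equation}
We may assume that $k\ge2$ and $j+k\le N$. Consider the grid cubes $P$ of side $b^{-\min\cK_{j+2}}$ that meet $\Delta$. By (K2), they are contained in $\Delta_j(x,3r)$. By \eqref{e:half} and independence, $|P\cap\Omega_{j+k}|\le2^{1-k}|P|$. By (K2) again, $\sigma_j(P\cap\Omega_{j+k})\le2^{2-k}\sigma_j(P)$. We sum over $P$, use \eqref{e:levelj}, and get \eqref{e:decay}.

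The sets $\Omega_i$ decrease. At a point of $\Delta$ that lies in exactly $k$ of the sets $\Omega_i$ with $i>j$, \eqref{e:onecorr} gives
$$|\nu_N-e|\le C(1+k)\eps\quad\text{and}\quad(1-\eps)^{dk}\le\frac{d\sigma_N}{d\sigma_j}\le\Big(\frac32\Big)^k.$$
Together with \eqref{e:decay}, this yields
\begin{equation}\label{e:bmo}
\int_\Delta|\nu_N-e|\,d\sigma_N\le C\eps r^d\sum_{k\ge0}(1+k)\Big(\frac34\Big)^k\le C\eps r^d.
\end{equation}
By \eqref{e:levelj} and \eqref{e:decay}, we can also choose $k=k(d)$ so that $\sigma_j(\Delta\sm\Omega_{j+k})\ge C^{-1}r^d$. Therefore $\sigma_N(\Delta)\ge C^{-1}r^d$. It follows that the average of $\nu_N$ on $\Delta$ is within $C\eps$ of $e$, and now \eqref{e:flat} and \eqref{e:bmo} give $\gamma(\Sigma)\le C\eps$. The second estimate in (i) is \eqref{e:bmo} for $x=0$ and $r=2\sqrt dR$.

\medskip\noindent{\bf Paths that avoid the holes are long.}
Let $\mathcal C=\{\chi_1=\dots=\chi_N=1\}$. We claim that for $0\le j\le N$, every path $\pi$ in $\mathcal C$ from $x$ to $y$ satisfies
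\begin{equation}\label{e:long}
\mathrm{length}(F\circ\pi)\ge(1+\kappa)^{N-j}\big(|F_j(x)-F_j(y)|-s_{j+1}\big).
\end{equation}
This is clear for $j=N$. Assume it for some $j\ge1$, and consider first a path with $|F_{j-1}(x)-F_{j-1}(y)|=s_j$. Cut it at the point $w$ of (S4), and apply \eqref{e:long} to the two parts. By (S1), its image under $F$ has length at least
$$(1+\kappa)^{N-j}\big((1+2\kappa)s_j-2s_{j+1}\big)\ge(1+\kappa)^{N-j+1}s_j.$$
A general path contains $\lfloor|F_{j-1}(x)-F_{j-1}(y)|/s_j\rfloor$ consecutive subpaths of this type. This proves \eqref{e:long} for $j-1$, and the claim follows.

\medskip\noindent{\bf Proof of (ii).}
Suppose that $f$ is an $L$-bi-Lipschitz map from $\Sigma'$ onto $\R^d$. Then $h=f\circ F$ is defined and $M$-bi-Lipschitz on $[-R,R]^d$. Let $Z_i$ be the image under $h$ of the set of centers of the holes of level $k_i$. This set is $t_i$-separated. The image of the double of each of these holes lies within
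$$M\sqrt d\,b^{-k_i-1}=at_i/4$$
of $Z_i$.

Set $p=h(0)$ and $q=h(10e_1)$, so that $9/L\le|p-q|\le11L$. By (K1), Lemma \ref{l:avoid} applies, with $J=Nb^d$. By \eqref{e:b}, it gives a path $\Gamma$ of length at most $22L$ that misses the images of all the doubled holes. Its endpoints lie within $1/(2L)$ of $p$ and $q$.

The path $f^{-1}(\Gamma)$ has length at most $22L^2$, and its endpoints lie within $1/2$ of $F(0)$ and $F(10e_1)$. So it stays in $B(0,22L^2+1)$. Hence it is of the form $F\circ\pi$, where $\pi$ is a path in $[-R+1,R-1]^d$ whose endpoints are at distance at least $8$ from each other. Since $\pi$ avoids the doubled holes, it lies in $\mathcal C$. Now \eqref{e:long}, with $j=0$, gives
$$22L^2\ge(1+\kappa)^N(8-s_1)\ge28L^2.$$
This contradiction completes the proof of Theorem \ref{t:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:CASSC}]
The first statement follows from Theorem \ref{t:local} with $\eps$ small enough. For the second one, fix $\eps$. For each integer $L\ge1$, dilate the corresponding surface by the factor $(2\sqrt dR)^{-1}$, and translate it by $10Le_1$. Let $\Sigma'$ coincide with this surface in $B_L=B(10Le_1,1)$, for every $L$, and with $\R^d\times\{0\}$ elsewhere. Then $\Sigma'$ is smooth and diffeomorphic to $\R^d$. By (ii), it is not bi-Lipschitz equivalent to $\R^d$.

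It remains to check \eqref{e:CASSC} for a ball $B(x,r)$ centered on $\Sigma'$. If this ball meets at most one of the $B_L$, we use (i). Otherwise $r\ge4$, and the ball meets at most $r$ of the $B_L$. By (i), each of them contributes at most $C\eps$ to the integral of $|\nu-e_{d+1}|$. The flat part of $\Sigma'\cap B(x,r)$ has measure at least $C^{-1}r^d$, and all of $\Sigma'$ lies within $\eps$ of $\R^d\times\{0\}$. So \eqref{e:CASSC} holds with the constant $C\eps$ in this case too.
\end{proof}

\end{document}
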